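\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Emb{\mathrm{Emb}}
\def\Diff{\mathrm{Diff}}
\def\Cont{\mathrm{Cont}}
\def\Leg{\mathrm{Leg}}
\def\FLeg{\mathrm{FLeg}}
\def\tb{\mathrm{tb}}
\def\rot{\mathrm{rot}}
\def\slk{\mathrm{sl}}
\def\Int{\mathrm{int}\,}
\def\id{\mathrm{id}}
\def\D{\mathcal{D}}

\title[Exotic families of Legendrian knots]{Exotic loops and spheres in spaces of Legendrian and transverse knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
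For every $k\geq 1$ we construct a $k$-sphere of Legendrian knots in the standard contact 3-sphere which is contractible among formal Legendrian knots but has infinite order in $\pi_k$ of the space of Legendrian knots. Such families exist in every closed tight contact 3-manifold, and also for transverse knots in the 3-sphere. For one fixed knot, a twice stabilized sum of four Chekanov knots, they exist in all degrees at least two, with exponentially growing rank. The families come from summands which compete for a limited supply of stabilizations. We detect them using the asphericity of spaces of smooth knots.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the homotopy type of spaces of Legendrian knots. Spaces of smooth knots and links in $S^3$ are well understood through the work of Hatcher \cite{Ha3}, Budney \cite{Bu}, and Havens and Koytcheff \cite{HK}. The last two authors sum up that theory as the absence of exotic loops. In a contact 3-manifold, the part of Legendrian knot theory explained by smooth topology and homotopy theory is recorded by the space $\FLeg$ of formal Legendrian knots, which contains the space $\Leg$ of genuine ones. Call a nontrivial element of the kernel of
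\[
\pi_k(\Leg)\to\pi_k(\FLeg)
\]
\emph{exotic}. The basic question about families of Legendrian knots is then the following.
\begin{quote}
Are there exotic loops, or exotic spheres of higher dimension, of Legendrian knots in the standard contact 3-sphere?
\end{quote}
We show that there are, in every dimension.

\subsection{Context: previous results on smooth and Legendrian knot spaces}

\begin{itemize}
\item Modulo rotations, the space of a nontrivial knot or nonsplit link in $S^3$ is aspherical. Its fundamental group is built from rotations and braidings of incompressible tori \cite{Ha3,Bu,HK}.
\item Chekanov \cite{Ch} and Eliashberg showed that $\pi_0(\Leg)\to\pi_0(\FLeg)$ is not injective. Etnyre and Honda \cite{EH} determined $\pi_0(\Leg)$ for connected sums: the summands are unique up to permuting them and shifting stabilizations between them.
\item K\'alm\'an \cite{Ka} found loops of Legendrian torus knots which are smoothly trivial but nontrivial in $\Leg$. Fern\'andez, Mart\'inez-Aguinaga and Presas \cite{FMP1} showed that these loops are already nontrivial in $\FLeg$, which left the question above open.
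\item Some components of $\Leg(S^3)$ have been computed, including those of the unknot and of certain torus knots and cables with maximal Thurston--Bennequin invariant \cite{FMP2,FM}. They are products of $U(2)$ with an aspherical space, in line with the smooth theory.
\item Mart\'inez-Aguinaga \cite{MA} recently showed that the maps on higher homotopy groups fail to be surjective.
\end{itemize}
Related rigidity is known for families of Legendrian submanifolds in higher dimensions \cite{SS}, and for contactomorphisms of reducible 3-manifolds \cite{FME}. To our knowledge, no exotic class of Legendrian knots in the standard $S^3$ or $\R^3$ was known for any $k\geq1$.

\subsection{Main results}

We first fix some notation. Let $K_{-1}$ and $K_1$ be Chekanov's two Legendrian $5_2$ knots, and let $S_+$ denote positive stabilization. For $1\leq k<r$, let $X_{r,k}$ be the $k$-skeleton of the cube $[-1,1]^r$. It consists of the points with at least $r-k$ coordinates equal to $\pm1$, and it is homotopy equivalent to a wedge of $k$-spheres.

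Let $(Y,\xi)$ be a closed, connected, tight contact 3-manifold. Let $L_Y$ be any null-homologous Legendrian knot in $Y$ which has irreducible exterior and maximizes $\tb$ in its smooth isotopy class. Such a knot always exists, and in $S^3$ we take the standard Legendrian unknot. Put
\[
L_{r,k}:=S_+^k\big(L_Y\,\#\,\underbrace{K_{-1}\#\cdots\#K_{-1}}_{r}\big).
\]

\subsubsection*{\textbf{Spaces of Legendrian knots}}

\begin{theorem}\label{T:Main}
For $1\leq k<r$ there is a map $\Lambda:X_{r,k}\to\Leg(Y,\xi)$, taking a vertex to $L_{r,k}$, with the following properties.
\begin{itemize}
\item[(A)] It is null-homotopic as a map to $\FLeg(Y,\xi)$.
\item[(B)] It is injective on $\pi_j$ for all $j\geq1$, and split injective for $j\geq 2$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{C:Main}
In every closed tight contact 3-manifold, and in the standard $\R^3$, the kernel of $\pi_j(\Leg,L)\to\pi_j(\FLeg,L)$
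\begin{itemize}
\item[(a)] contains $\pi_j(S^k)$ for all $j\geq 1$, and in particular $\Z$ for $j=k$, if $L=L_{k+1,k}$;
\item[(b)] contains a free group of rank five if $j=1$ and $L=L_{3,1}$;
\item[(c)] has positive rank for every $j\geq2$, growing at least exponentially in $j$, if $L=L_{4,2}$.
\end{itemize}
\end{corollary}

So the asphericity of smooth knot spaces has no Legendrian counterpart. For example, the component of $L_{3,2}$ in $\Leg(S^3)$ has nonzero $\pi_2$, and hence is not the product of $U(2)$ with an aspherical space.

\begin{example}\label{Ex:Loop}
The knots $K_{-1}$ and $K_1$ are not Legendrian isotopic, but they become so after one stabilization. Start with $K_{-1}\#K_{-1}$ and add a single zigzag. Use the zigzag to change the first summand into $K_1$, then to change the second, then to change the first back, and finally to change the second back. This is the loop $X_{2,1}\to\Leg$. With two zigzags the changes could be made simultaneously, and the loop would bound a square. The theorem says that with one zigzag it bounds no disk at all.
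\end{example}

\subsubsection*{\textbf{Spaces of transverse knots}}

\begin{theorem}\label{T:Transverse}
For $1\leq k<r$ there is a map from $X_{r,k}$ to the space of transverse knots in the standard $S^3$ which is injective on all homotopy groups and null-homotopic among formal transverse knots.
\end{theorem}

\subsubsection*{\textbf{Groups of contactomorphisms}}

The group $\Diff(Y;L_{r,k})$ of diffeomorphisms fixing the knot pointwise has contractible components. Its subgroup $\Cont(Y;L_{r,k})$ of contactomorphisms behaves differently.

\begin{corollary}\label{C:Cont}
For all $j\geq1$, the group $\pi_j(X_{r,k})$ embeds in the kernel of
\[
\pi_{j-1}\Cont(Y;L_{r,k})\to\pi_{j-1}\Diff(Y;L_{r,k}).
\]
\end{corollary}

\subsubsection*{\textbf{Miscellaneous remarks}}

The idea of passing stabilizations between summands is due to Etnyre and Honda, and Theorem \ref{T:Main} shows that it leaves a trace in every degree. We need no convex surface theory with parameters. The smooth theory supplies a continuous choice of balls around the summands. Contact topology is then applied to one knot at a time, to show that certain open conditions on these balls cover the space. We model stabilizations by helices around a transverse curve, as in the theory of Legendrian approximations \cite{EFM}.

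We do not determine the full homotopy type of any component. All our examples are composite, and the question remains open for prime knots and for stabilized unknots.

\subsection{Organization of the paper}

Section \ref{S:Prelims} fixes conventions and states the results that we quote. Section \ref{S:Diff} replaces the space of Legendrian knots by a space of diffeomorphisms. Section \ref{S:Families} constructs $\Lambda$ and proves part (A) of Theorem \ref{T:Main}, and Section \ref{S:Closures} proves part (B). Section \ref{S:Further} treats transverse knots and contactomorphisms. Section \ref{S:Table} lists examples.

\section{Preliminaries}\label{S:Prelims}

\subsection{Notation and basic definitions}

\begin{itemize}
\item Contact structures are cooriented, and contactomorphisms preserve coorientations. Knots are parametrized, hence oriented. Spaces of maps carry the $C^\infty$ topology. We write $\cong$ for Legendrian isotopy.
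\item A \emph{formal Legendrian knot} is an embedding $f:S^1\to Y$ with a homotopy $F_s$, $s\in[0,1]$, of nowhere zero vector fields along $f$ such that $F_0=f'$ and $F_1\in\xi$. A Legendrian knot is a formal one via the constant homotopy. For a \emph{formal transverse knot}, $F_1$ is instead positively transverse to $\xi$.
\item The stabilization $S_\pm$ lowers $\tb$ by $1$ and changes $\rot$ by $\pm1$. The positive transverse push-off of a Legendrian knot in $S^3$ has self-linking number $\slk=\tb-\rot$, which is odd.
\item We view $S^3\subset\C^2$ with its standard contact structure. The \emph{standard unknot} is the Legendrian great circle $U=\{(w,\overline w): |w|^2=1/2\}$. Let $B_0$ be a hemisphere centered at a point of $U$. The \emph{dilation} is the one-parameter subgroup of $PU(2,1)$ which translates along the diameter through that point. It is a contact flow which preserves $U$, is transverse to $\partial B_0$, and contracts the complement of the antipode to the center of $B_0$.
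\end{itemize}

\subsection{Background results}\label{S:Background}

\begin{itemize}
\item (Bennequin \cite{Be}, Eliashberg \cite{El1}.) In a tight manifold, a Legendrian knot bounding a surface of genus $g$ has $\tb\leq 2g-1$. In $S^3$ the same bound holds for $\slk$ of a transverse knot. Every closed oriented 3-manifold contains a fibered knot \cite{My}, and such a knot is null-homologous with irreducible exterior. Hence $L_Y$ exists.
\item (Eliashberg--Fraser \cite{EF}, Eliashberg \cite{El2}.) Legendrian unknots in $S^3$ are classified by $(\tb,\rot)$. Those with $\tb=-1$ are isotopic to $U$, and those with $\tb=-2$ to $S_\pm U$. Transverse unknots are classified by $\slk$.
\item (Etnyre--Ng--V\'ertesi \cite[Theorem 1.1]{ENV}, extending \cite{Ch,EFM}.) For $n\geq2$, let $J_n$ be the twist knot with $-2n$ half-twists, in the convention of \cite{ENV}. It is hyperbolic of genus one. It has $\lceil n^2/2\rceil$ Legendrian representatives with $(\tb,\rot)=(1,0)$. They fall into $\lceil n/2\rceil$ classes after any positive number of stabilizations of one sign, and into one class after $S_+S_-$.
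\item (Epstein--Fuchs--Meyer \cite{EFM}.) Two Legendrian knots in $S^3$ have transversely isotopic push-offs if and only if they have a common negative stabilization.
\item (Hatcher \cite{Ha1,Ha2}, Ivanov \cite{Iv}.) If $E$ is a Haken manifold with nonempty boundary, then $\Diff(E;\partial E)$ has contractible components.
\end{itemize}

Chekanov's knots are the two representatives of $J:=J_2$ with $\tb=1$. Thus $1$ is the maximal value of $\tb$ in the knot type $J$, and
\begin{equation}\label{E:Pair}
K_{-1}\not\cong K_1,\qquad S_+K_{-1}\cong S_+K_1 .
\end{equation}

\subsection{Connected sums}

\begin{definition}
Let $L$ be a Legendrian knot in $Y$. A smooth closed ball $B\subset Y$ is \emph{adapted} to $L$ if $\partial B$ meets $L$ transversely in two points. It is \emph{standard} if moreover there is a contactomorphism $\psi$ from a neighborhood of $B$ to a neighborhood of $B_0$ which takes $B$ to $B_0$ and, near $\partial B$, takes $L$ to $U$ as oriented curves. Given $\psi$, the \emph{inner} and \emph{outer knots} are
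\[
L^B:=\psi(L\cap B)\cup(U-B_0)\subset S^3,\qquad L_B:=(L-B)\cup\psi^{-1}(U\cap B_0)\subset Y.
\]
\end{definition}

\begin{proposition}[Etnyre--Honda {\cite[Section 3]{EH}}]\label{P:Sums}
Suppose that $\xi$ is tight.
\begin{itemize}
\item[(a)] If $B$ is adapted to $L$, then every neighborhood of $B$ contains a standard ball $B'$ such that $B\subset\Int B'$ and $L$ meets the shell $B'-\Int B$ in two product arcs.
\item[(b)] Two Legendrian arcs in $B_0$ which agree with $U$ near $\partial B_0$ are isotopic through such arcs if their unions with $U-B_0$ are Legendrian isotopic.
\item[(c)] If $B$ is standard, the isotopy class of $L$ depends only on those of $L_B$ and $L^B$. We write $L\cong L_B\#L^B$. One has $L\#U\cong L$ and $L\#S_+U\cong S_+L$. For null-homologous $L$,
\[
\tb(L)=\tb(L_B)+\tb(L^B)+1 .
\]
\end{itemize}
\end{proposition}

We recall the arguments for (a) and (b), since we need them in this local form. For (a), work in a thin collar outside $B$, and let $S$ be a level sphere meeting $L$ at $p$ and $q$. Using Darboux charts along $L$, move $S$ near these points so that the germs of $(\xi,L,S)$ agree with those of $U$ and $\partial B_0$ in $S^3$. The dilation then gives a contact vector field near $p$ and $q$, tangent to $L$ and transverse to $S$. A small perturbation away from $p$ and $q$ makes $S$ convex, with a contact vector field extending these germs. The dividing set is connected because $\xi$ is tight. Giroux's flexibility theorem \cite{Gi}, applied in a small neighborhood of $S$ and relative to the two germs, gives $S$ the characteristic foliation of $\partial B_0$. The resulting contactomorphism of neighborhoods extends over the balls by \cite{El1}.

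For (b), use $U(2)$ and contact isotopy extension to make the given isotopy stationary near the antipode of the center of $B_0$. The dilation then pushes it into $B_0$.

\section{Legendrian knots and spaces of diffeomorphisms}\label{S:Diff}

Fix $r$ and $k$, and let $f:S^1\to Y$ be a Legendrian knot isotopic to $L_{r,k}$. Define
\[
\D:=\{\varphi\in\Diff_0(Y):\ \varphi\circ f\text{ is Legendrian and }\tb(\varphi\circ f)=\tb(f)\}.
\]
A point of $\D$ determines a Legendrian knot, and it also transports any chosen system of balls around the summands of $f$. The next proposition says that up to homotopy this extra information amounts to passing to a covering space. For $Y=S^3$ it is a restatement of Hatcher's asphericity theorem. We follow the proof of \cite[Proposition 3.4]{HK}.

\begin{proposition}\label{P:Cover}
The map $e:\D\to\Leg(Y,\xi)$, $\varphi\mapsto\varphi\circ f$, is injective on $\pi_1$ and bijective on $\pi_j$ for $j\geq2$.
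\end{proposition}

\begin{proof}
The map $e$ is the pullback of the fibration $\Diff_0(Y)\to\Emb(S^1,Y)$ to a union of components of $\Leg$. Its fiber is a union of components of $\Diff(Y;f)$, so it suffices to show that these are weakly contractible.

The exterior $E$ of $f$ is obtained by gluing $r$ copies of the exterior of $J$ to the exterior of $L_Y$ along meridional annuli. The annuli are $\pi_1$-injective, since the meridian has infinite order in the homology of each piece. So $E$ is irreducible, hence Haken, and $\pi_1(E)$ contains the group of $J$.

Restriction to a tubular neighborhood of $f$ gives, up to homotopy, a fibration
\[
\Diff(E;\partial E)\to\Diff^+(Y;f)\to \mathrm{Map}(S^1,SO_2)\simeq\Z\times S^1 .
\]
Its fiber has contractible components. It remains to see that $\pi_1(S^1)\to\pi_0\Diff(E;\partial E)$ is injective. A generator maps to the meridional twist in a collar of $\partial E$. With a basepoint on $\partial E$, this twist acts on $\pi_1(E)$ as conjugation by the meridian. No nonzero power of the meridian is central, because the group of the hyperbolic knot $J$ has trivial center.
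\end{proof}

\section{Families of Legendrian knots in the solid torus}\label{S:Families}

We build $\Lambda$ in a rotationally symmetric solid torus. There a stabilization is a full turn of a helix, and any real fraction of a turn can be moved past a summand by rotating that summand rigidly. This makes all the moves compatible with one another. In this section we use only the second half of \eqref{E:Pair}.

\subsection{Slabs and helices}

On $W:=\{(w_1,w_2)\in S^3:w_1\neq0\}$ take the coordinates
\[
z=\frac{\arg w_1}{2\pi}\in\R/\Z,\qquad \rho=\frac{|w_2|}{|w_1|},\qquad \theta=\frac{\arg w_2}{2\pi}\in\R/\Z .
\]
Then $W=S^1\times\R^2$, with polar coordinates $(\rho,\theta)$ on $\R^2$ and contact form $dz+\rho^2d\theta$. The rotations $R_\tau(z,\rho,\theta):=(z,\rho,\theta-\tau)$ are contactomorphisms, and $U$ is the graph $z\mapsto(z,1,-z)$.

Let $I\subset(0,1)$ be a compact interval. An \emph{$I$-arc} is a Legendrian embedding $\gamma:I\to I\times\R^2$ which agrees with $U$ near $\partial I$ and maps $\Int I$ into $\Int I\times\R^2$. Its union with the rest of $U$ is a Legendrian knot $\widehat\gamma$ in $S^3$. By a \emph{cylinder} we mean a set $I\times\{\rho\leq c\}$ with its corners rounded in a rotationally symmetric way.

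\begin{lemma}\label{L:Slab}
\begin{itemize}
\item[(a)] Two $I$-arcs $\gamma$ and $\gamma'$ with $\widehat\gamma\cong\widehat{\gamma'}$ are isotopic through $I$-arcs, by an isotopy supported in a compact subset of $\Int I\times\R^2$.
\item[(b)] If $\gamma$ and $\eta$ are arcs over intervals with disjoint interiors, inserting both into $U$ gives $\widehat\eta\,\#\,\widehat\gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a cylinder in $\Int I\times\R^2$ outside which $\gamma$ and $\gamma'$ agree with $U$. Enlarge it, within $\Int I\times\R^2$, to a ball $B$ which is standard for $U$. The unknots $U_B$ and $U^B$ have $\tb\leq-1$, and their invariants add up to $-2$. So both are isotopic to $U$. Since $\widehat\gamma_B=U_B$, we get $\widehat\gamma\cong\widehat\gamma^B$, and likewise for $\gamma'$. Part (a) now follows from Proposition \ref{P:Sums}(b). The knot in part (b) has inner knot $\widehat\gamma^B$. Its outer knot is isotopic to $\widehat\eta$, by Proposition \ref{P:Sums}(b) applied to $U^B\cong U$.
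\end{proof}

Fix a smooth function $g:\R\to(0,\infty)$ with $g(s)=1+s$ for $s\geq0$. Let $\beta:I\to[0,1]$ be smooth and nondecreasing, equal to $0$ near the left end and to $1$ near the right end. For $t\in\R$, the \emph{helix with $t$ extra turns} is the graph $\eta_I(t)$ given by
\begin{equation}\label{E:Helix}
\theta(z)=-z-t\beta(z),\qquad \rho(z)=g\big(t\beta'(z)\big)^{-1/2}.
\end{equation}
It agrees with $U$ near its left end and with $R_tU$ near its right end. For $t\geq0$ we have $\rho^2\theta'=-1$, so it is Legendrian. For every $t$ it is formally Legendrian, via
\begin{equation}\label{E:Formal}
F_s=\partial_z+\rho'\,\partial_\rho+\big((1-s)\theta'-s\rho^{-2}\big)\,\partial_\theta .
\end{equation}
This field never vanishes, and it is independent of $s$ wherever the helix is Legendrian.

The knot $\widehat{\eta_I(1)}$ is isotopic through Legendrian graphs to the line $\theta=-2z$ on the torus $\rho^2=1/2$. This is an unknot. Its contact framing is its torus framing, since $\partial_\rho$ lies in the contact planes, so it has $\tb=-2$. Reversing orientations interchanges $S_+$ and $S_-$. We may therefore orient all our curves, once and for all, so that
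\begin{equation}\label{E:Turn}
\widehat{\eta_I(1)}\cong S_+U .
\end{equation}

\subsection{Changing one summand}

\begin{lemma}\label{L:Path}
For each $I$ there are a continuous function $t:[-1,1]\to[0,1]$ with $t(\pm1)=0$ and a path $\gamma(v)$, $v\in[-1,1]$, of properly embedded Legendrian arcs in $I\times\R^2$ such that
\begin{itemize}
\item[(i)] $\gamma(v)$ agrees with $U$ near the left end of the slab and with $R_{t(v)}U$ near the right end;
\item[(ii)] $\widehat{\gamma(\epsilon)}\cong K_\epsilon$ for $\epsilon=\pm1$.
\end{itemize}
\end{lemma}

\begin{proof}
Cut $I$ into a left half $I'$ and a right half $I''$. Tying $K_\epsilon$ into $U$ in a small Darboux ball gives an $I'$-arc $\kappa_\epsilon$ with $\widehat{\kappa_\epsilon}\cong K_\epsilon$. The path has three stages. First follow $\kappa_{-1}\cup\eta_{I''}(t)$ as $t$ increases from $0$ to $1$. By Lemma \ref{L:Slab}(b) and \eqref{E:Turn}, the $I$-arc $\kappa_\epsilon\cup\eta_{I''}(1)$ closes up to $S_+K_\epsilon$. So by \eqref{E:Pair} and Lemma \ref{L:Slab}(a) we can next move $\kappa_{-1}\cup\eta_{I''}(1)$ to $\kappa_1\cup\eta_{I''}(1)$ through $I$-arcs. During this stage we set $t=1$, noting that $R_1=\id$. Finally follow $\kappa_1\cup\eta_{I''}(t)$ as $t$ decreases to $0$.
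\end{proof}

\subsection{The family over the cube}

Choose disjoint intervals $I_1,\dots,I_r,I_{r+1}$ in $(0,1)$, in increasing order. For $i\leq r$, let $\gamma_i$ and $t_i$ be given by Lemma \ref{L:Path} for $I_i$. The last interval holds the turns that are not in use. For $u\in[-1,1]^r$, put $\tau_0=0$ and $\tau_i=t_1(u_1)+\dots+t_i(u_i)$. Define a knot $\Lambda(u)$ in $W$ by
\[
\Lambda(u)=
\begin{cases}
R_{\tau_{i-1}}\,\gamma_i(u_i) &\text{over } I_i,\ 1\leq i\leq r,\\
R_{\tau_i}\,U &\text{between } I_i \text{ and } I_{i+1},\ 1\leq i\leq r,\\
R_{\tau_r}\,\eta_{I_{r+1}}(k-\tau_r) &\text{over } I_{r+1},\\
U &\text{elsewhere.}
\end{cases}
\]
The pieces fit together because $R_k=\id$. They lie in slabs with disjoint interiors, so $\Lambda(u)$ is embedded. For $i\leq r$, let $B_i$ be a cylinder over $I_i$ wide enough to contain all the arcs $\gamma_i(v)$ away from its side. The balls $B_i$ are disjoint, and each is adapted to every $\Lambda(u)$.

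To pass from $S^3$ to $Y$, enlarge a cylinder containing all the $B_i$ and all the helices over $I_{r+1}$ to a ball $C$ which is standard for $U$. Its chart turns the arcs $\Lambda(u)\cap C$ into arcs in $B_0$ which agree with $U$ near the boundary. A small Darboux ball around a point of $L_Y$ is a copy of the pair $(B_0,U\cap B_0)$, and we insert the arcs there. We keep the names $\Lambda(u)$ and $B_i$ for the resulting knots and balls in $Y$.

Let $u_0=(-1,\dots,-1)$. A helix with $k$ extra turns is isotopic to $k$ consecutive helices with one extra turn each. Hence $\Lambda(u_0)\cong L_{r,k}$ by Lemma \ref{L:Slab}(b) and \eqref{E:Turn}. We take $f=\Lambda(u_0)$ in the definition of $\D$. By Proposition \ref{P:Sums}(c),
\begin{equation}\label{E:tb}
\tb(f)=\tb(L_Y)+2r-k .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:Main}, part (A)]
If $u\in X_{r,k}$, at most $k$ of the numbers $t_i(u_i)$ are nonzero. Then $k-\tau_r\geq0$, so $\Lambda(u)$ is Legendrian. For arbitrary $u$, use the homotopy \eqref{E:Formal} over $I_{r+1}$ and the constant homotopy elsewhere. This extends $\Lambda|_{X_{r,k}}$ to a map from the whole cube to $\FLeg(Y,\xi)$.
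\end{proof}

\begin{lemma}\label{L:Lift}
There is a map $\Phi:X_{r,k}\to\D$ such that $e\circ\Phi=\Lambda$, $\Phi(u_0)=\id$, and each $\Phi(u)$ preserves each $B_i$.
\end{lemma}

\begin{proof}
We construct $\Phi$ on the whole cube, with values in $\Diff_0(Y)$. Near the spheres $\partial B_i$, the knot $\Lambda(u)$ differs from $f$ by rotations through the real angles $\tau_{i-1}$ and $\tau_i$. These are realized by diffeomorphisms $(z,\rho,\theta)\mapsto(z,\rho,\theta-\chi_u(z,\rho))$, where $\chi_u$ is a linear combination of fixed bump functions with coefficients $\tau_i$. Such diffeomorphisms preserve the cylinders. After undoing them, the family of knots is constant near the spheres $\partial B_i$. Since the cube is contractible, isotopy extension with parameters, relative to these spheres, completes the construction.
\end{proof}

\section{Closures of summands}\label{S:Closures}

We now construct a left homotopy inverse to $\Phi$. Roughly, a ball around a summand which contains no stabilization has a well-defined Legendrian type, and $k$ stabilizations can occupy at most $k$ of the $r$ balls. The following definition makes this precise for balls whose boundary is in arbitrary position with respect to $\xi$.

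\subsection{Maximal closures}

\begin{definition}
Let $B$ be adapted to a Legendrian knot $L$ in $Y$, and suppose that the arc $L\cap B$ has knot type $J$. A \emph{closure of $L$ at $B$} is a Legendrian knot $K\subset S^3$ together with a contact embedding $\iota:N\to S^3$ of an open neighborhood of $B$, such that $\iota^{-1}(K)=L\cap N$ as oriented curves and $K$ meets the ball $S^3-\Int\iota(B)$ in an unknotted arc. Then $K$ has smooth type $J$, so $\tb(K)\leq1$. The closure is \emph{maximal} if $\tb(K)=1$.
\end{definition}

\begin{lemma}\label{L:Unique}
Any two maximal closures of $L$ at $B$ are Legendrian isotopic.
\end{lemma}

\begin{proof}
By Proposition \ref{P:Sums}(a), enlarge $B$ to a standard ball $B'$ lying in the domains of both embeddings. Let $(K,\iota)$ be either closure. The ball $\iota(B')$ is standard for $K$, with inner knot $L^{B'}$ and with an unknot $O$ as outer knot. Thus
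\[
1=\tb(K)=\tb(O)+\tb(L^{B'})+1 .
\]
Since $\tb(O)\leq-1$ and $\tb(L^{B'})\leq1$, we get $\tb(O)=-1$. So $O\cong U$ and $K\cong L^{B'}$. The latter knot is the same for both closures.
\end{proof}

For $i=1,\dots,r$, define subsets of $\D$ by
\begin{align*}
A_i^-&:=\{\varphi:\ \varphi\circ f\text{ has a maximal closure at }\varphi(B_i)\text{ which is isotopic to }K_{-1}\},\\
A_i^+&:=\{\varphi:\ \varphi\circ f\text{ has a maximal closure at }\varphi(B_i)\text{ which is not isotopic to }K_{-1}\}.
\end{align*}
By Lemma \ref{L:Unique}, $A_i^-$ and $A_i^+$ are disjoint.

\begin{lemma}\label{L:Open}
The sets $A_i^\pm$ are open.
\end{lemma}

\begin{proof}
Let $(K,\iota)$ be a closure of $\varphi\circ f$ at $\varphi(B_i)$. It is also a closure at every ball sufficiently $C^\infty$-close to $\varphi(B_i)$. If $\varphi'\in\D$ is close to $\varphi$, then by contact isotopy extension there is a contactomorphism $\chi$ close to the identity which takes the image of $\varphi'\circ f$ to that of $\varphi\circ f$. The ball $\chi\varphi'(B_i)$ is close to $\varphi(B_i)$. Hence $(K,\iota\circ\chi)$ is a closure of $\varphi'\circ f$ at $\varphi'(B_i)$.
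\end{proof}

\begin{lemma}\label{L:Count}
Every $\varphi\in\D$ lies in $A_i^-\cup A_i^+$ for at least $r-k$ values of $i$.
\end{lemma}

\begin{proof}
Put $L=\varphi\circ f$, and enlarge the balls $\varphi(B_i)$ to disjoint standard balls. Each inner knot $L_i$ is a closure of $L$ at $\varphi(B_i)$. Passing to the outer knot at all $r$ balls in turn leaves a Legendrian knot $L_0$. It is smoothly isotopic to $L_Y$, because $\varphi\in\Diff_0(Y)$, so $\tb(L_0)\leq\tb(L_Y)$. By \eqref{E:tb} and Proposition \ref{P:Sums}(c),
\[
\tb(L_Y)+2r-k=\tb(L_0)+\sum_{i=1}^r\big(\tb(L_i)+1\big).
\]
Therefore $\sum_i\big(1-\tb(L_i)\big)\leq k$. The terms are nonnegative integers, so at least $r-k$ of them vanish.
\end{proof}

\subsection{The retraction}

\begin{proposition}\label{P:Retract}
There is a map $q:\D\to X_{r,k}$ such that $q\circ\Phi$ is homotopic to the identity.
\end{proposition}

\begin{proof}
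Since $\D$ is metrizable, Lemma \ref{L:Open} provides continuous functions $\lambda_i^\pm:\D\to[0,1]$ which are positive exactly on $A_i^\pm$. Put $h_i=\lambda_i^+-\lambda_i^-$. As $A_i^+$ and $A_i^-$ are disjoint, $h_i$ is positive on the first set and negative on the second. By Lemma \ref{L:Count}, $h=(h_1,\dots,h_r)$ takes values in
\[
Z:=\{x\in\R^r:\ \text{at most $k$ coordinates of $x$ vanish}\}.
\]
This space retracts onto $X_{r,k}$. Indeed, for $x\in Z$ the $(k+1)$-st smallest of the numbers $|x_i|$ is positive. Divide $x$ by this number and truncate each coordinate to $[-1,1]$. Let $q$ be $h$ followed by this retraction.

Now let $u\in X_{r,k}$, and suppose that $u_i=\epsilon\in\{-1,1\}$. Then $\tau_i=\tau_{i-1}$, so near $B_i$ the knot $\Lambda(u)$ coincides with a rotated copy of $\widehat{\gamma_i(\epsilon)}\cong K_\epsilon$. That copy is a maximal closure of $\Lambda(u)$ at $B_i=\Phi(u)(B_i)$. Since $K_1\not\cong K_{-1}$, the number $h_i(\Phi(u))$ is nonzero and has the sign of $u_i$. This holds for at least $r-k$ indices, so the segment from $u$ to $h(\Phi(u))$ stays in $Z$. Retracting these segments to $X_{r,k}$ gives the homotopy.
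\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Main}, part (B)]
By Proposition \ref{P:Retract}, $\Phi$ is split injective on every $\pi_j$. Since $\Lambda=e\circ\Phi$, the result follows from Proposition \ref{P:Cover}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Main}]
The space $X_{k+1,k}$ is a $k$-sphere. Counting cells shows that $X_{3,1}$ is a wedge of five circles and $X_{4,2}$ a wedge of seven 2-spheres, up to homotopy. The rational homotopy Lie algebra of the latter is free on seven generators of degree one \cite{Hi}. It is nonzero in every positive degree and grows exponentially. This proves the corollary for closed $Y$.

For $Y=S^3$, the family and its formal null-homotopy lie in a ball, so they miss a point. The complement of that point is the standard $\R^3$. A class which is nontrivial in $\Leg(S^3)$ is also nontrivial in $\Leg(\R^3)$.
\end{proof}

\section{Transverse knots and contactomorphisms}\label{S:Further}

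\begin{proof}[Proof of Theorem \ref{T:Transverse}]
We now take $J=J_3$. By Section \ref{S:Background}, it has two representatives with $(\tb,\rot)=(1,0)$ which remain distinct under all negative stabilizations. Let $K_{-1}$ and $K_1$ now denote their images under $S_-$. Then $S_+K_{-1}\cong S_+K_1$, while the push-offs $T_{-1}$ and $T_1$ are not transversely isotopic. Both push-offs have the maximal value $\slk=1$.

Carry out Section \ref{S:Families} in $S^3$ with this pair. Push each $\Lambda(u)$ a small fixed distance along the normal to $F_1$ in the contact plane, on the side which gives positive push-offs. Over $X_{r,k}$ we obtain transverse knots $T(u)$ with $\slk=2r-2k-1$. Tilting $F_1$ toward the Reeb field turns the formal extension over the cube into a null-homotopy of $T$ among formal transverse knots. Composing $\Phi$ with small ambient isotopies which realize the push-off, we lift $T$ to the transverse analogue of $\D$. Proposition \ref{P:Cover} applies unchanged.

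The arguments recalled after Proposition \ref{P:Sums} also work for transverse knots, with a Hopf circle in place of $U$. The points $p$ and $q$ are then the two poles of the characteristic foliation. The additivity formula holds with $\slk$ in place of $\tb$. Transverse unknots have $\slk\leq-1$, with equality only for the class of the Hopf circle. Call a transverse closure maximal if it has $\slk=1$. Then the proofs of Lemmas \ref{L:Unique} and \ref{L:Open} apply as written. The computation in Lemma \ref{L:Count} gives $\sum_i(1-\slk(L_i))\leq2k$. Each term is even and nonnegative, so again at least $r-k$ terms vanish.

Finally, the push-off is given by a local formula. So when $u_i=\epsilon\in\{-1,1\}$, the knot $T(u)$ has a closure of type $T_\epsilon$ at its $i$-th ball. The proof of Proposition \ref{P:Retract} now gives a left homotopy inverse to the lift of $T$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Cont}]
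Let $\partial:\pi_j(\Leg,f)\to\pi_{j-1}\Cont(Y;f)$ be the boundary homomorphism of the fibration $\Cont(Y)\to\Leg(Y,\xi)$. Since $\Lambda$ is null-homotopic in $\Emb(S^1,Y)$, the image of $\partial\circ\Lambda_*$ dies in $\pi_{j-1}\Diff(Y;f)$.

Suppose that $\partial\Lambda_*\sigma$ is trivial. Then $\Lambda_*\sigma=e_*[c]$ for a based map $c:S^j\to\Cont_0(Y)\subset\D$. By Proposition \ref{P:Cover}, $\Phi_*\sigma=[c]$. The identity lies in every $A_i^-$, and closures are carried along by contactomorphisms, so the image of $c$ also lies in every $A_i^-$. Thus $h\circ c$ takes values in the negative orthant, a convex subset of $Z$. Hence $q\circ c$ is null-homotopic, and $\sigma$ is trivial by Proposition \ref{P:Retract}.
\end{proof}

\section{Table summarizing examples}\label{S:Table}

The table lists some cases of Theorem \ref{T:Main} in $S^3$. There $L_{r,k}$ is smoothly a sum of $r$ copies of $5_2$, with $\tb=2r-k-1$ and $\rot=k$.

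\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|}
\hline
knot & $(\tb,\rot)$ & $X_{r,k}$ & exotic classes\\
\hline\hline
$L_{2,1}$ (Example \ref{Ex:Loop}) & $(2,1)$ & $S^1$ & $\Z$ in $\pi_1$\\
\hline
$L_{3,1}$ & $(4,1)$ & $\bigvee_5S^1$ & a free group of rank 5 in $\pi_1$\\
\hline
$L_{3,2}$ & $(3,2)$ & $S^2$ & $\Z$ in $\pi_2$ and $\pi_3$, $\Z/2$ in $\pi_4$\\
\hline
$L_{4,2}$ & $(5,2)$ & $\bigvee_7S^2$ & $\Z^7$ in $\pi_2$, positive rank in all $\pi_j$, $j\geq2$\\
\hline
$L_{k+1,k}$ & $(k+1,k)$ & $S^k$ & $\pi_j(S^k)$ in $\pi_j$\\
\hline
\end{tabular}
\end{center}

\end{document}
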